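\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem*{theorem*}{Theorem}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{claim}{Claim}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Out}{\mathrm{Out}}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\CAT}{\mathrm{CAT}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}

\begin{document}

\title{Nielsen realisation for CAT($-1$) groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We show that a group with a $\CAT(-1)$ subgroup of finite index is itself $\CAT(-1)$, so that being $\CAT(-1)$ is a commensurability invariant. In particular, if $M$ is a compact locally $\CAT(-1)$ space, then every finite subgroup of $\Out(\pi_1 M)$ is induced by a group of isometries of a compact locally $\CAT(-1)$ space with the same fundamental group.
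\end{abstract}

\section{Introduction}

A \emph{$\CAT(-1)$ group} is a group that acts geometrically (properly, cocompactly and by isometries) on a proper $\CAT(-1)$ space. The first examples are finitely generated free groups and fundamental groups of closed negatively curved manifolds.

Such groups were the model for Gromov's hyperbolic groups~\cite{Gro}, and for a long time it was conceivable that the two classes coincide. A recent preprint~\cite{OAI} constructs a hyperbolic group that has no geometric action even on a $\CAT(0)$ space. Closure properties of the class of $\CAT(-1)$ groups therefore cannot be read off from those of hyperbolic groups: the spaces have to be built.

\smallskip
The most basic of these properties is closure under finite extensions, and it is a form of \emph{Nielsen realisation}. If $\Gamma$ is centre-free and $F<\Out(\Gamma)$ is finite, then realising $F$ by isometries amounts to finding a geometric action of the preimage of $F$ in $\Aut(\Gamma)$. This was achieved for free groups by Culler~\cite{Cul}, Khramtsov~\cite{Khr} and Zimmermann~\cite{Zim}, and for surface groups by Kerckhoff~\cite{Ker}. For the other uniform lattices of rank one it follows from Mostow rigidity~\cite{Mos}. Schoen and Yau~\cite{SY} raised the question for closed non-positively curved manifolds. With the smooth manifold kept fixed the answer is negative even in negative curvature, as Farrell and Jones showed~\cite{FJ}; see Tshishiku--Zou~\cite{TZ} for positive results in dimension three.

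Once singular spaces are allowed, one is asking whether every virtually $\CAT(0)$ group is $\CAT(0)$. Andrew, Hughes and Valiunas~\cite{AHV} record this as a long-standing open problem, and settle it for finite extensions of centreless $\CAT(0)$ Leary--Minasyan groups. Hensel and Kielak proved realisation theorems for free products and limit groups~\cite{HK2}, and for a large class of untwisted automorphisms of right-angled Artin groups~\cite{HK}. Fioravanti~\cite{Fio} extended the latter to automorphisms preserving a cubical coarse median. These results depend on splittings or on cubulations, and a $\CAT(-1)$ group need have neither.

\smallskip
There is an obvious first attempt. If a subgroup of index $n$ in $G$ acts geometrically on $X$, then $G$ acts properly on $X^n$. But this product contains flats, and the action is not cocompact. Passing to a convex subset does not help in general: the factors may assign different translation lengths to the same element, and then geodesics between orbit points drift away from the orbit.

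We use a subset of $X^n$ that is not convex, and we change its metric. This solves the problem for all $\CAT(-1)$ groups.

\begin{theorem*}
Let $G$ be a group with a subgroup of finite index that acts geometrically on a proper $\CAT(-1)$ space. Then $G$ acts geometrically on a proper $\CAT(-1)$ space.
\end{theorem*}

To our knowledge, it was not previously known that such a group $G$ is even $\CAT(0)$. The consequences for commensurability and for finite subgroups of $\Out(\pi_1M)$ are Corollaries~\ref{cor: commensurable} and~\ref{cor: nielsen}. The space we construct is in general not a manifold, and its dimension may exceed that of $X$. We make no claim about finite extensions of arbitrary $\CAT(0)$ groups.

\subsection{Outline of the proof}

The strategy resembles that of~\cite{HK}. There a realisation is assembled from products of smaller ones. One carries along a whole system of convex pieces, with axioms saying how they meet, and glues inductively along their intersections. The pieces in~\cite{HK} come from invariant subgraphs of the defining graph. We have no such subgraphs, so we must first find the pieces, and then find a substitute for the axioms.

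Our pieces are coarse half-spaces in the factors of $Y=X^n$. In Section~\ref{sec: hulls} we show that they can be taken to be convex. We then define a \emph{core} $\Omega\subseteq Y$ by a $G$-invariant family of conditions, each of the form `$x$ lies in at least one of these two half-spaces'. The conditions stop the coordinates of $x$ from representing far apart elements of $G$, and so $G$ acts cocompactly on $\Omega$.

The substitute for the axioms is that the nearest-point projection to any piece should preserve the other pieces. In Section~\ref{sec: gluing} we show that under this hypothesis a set such as $\Omega$ is an iterated convex gluing, and so inherits the curvature bound of the ambient space. The hypothesis holds near each point of $\Omega$, because all the half-spaces that matter there face a common centre.

Since $Y$ is only $\CAT(0)$, one more ingredient is needed. In Section~\ref{sec: warping} we warp each factor slightly over the others, and obtain an invariant metric of negative curvature near an orbit. The half-spaces are perturbed beforehand, so that their properties survive the warping. The core is defined in Section~\ref{sec: main}. We show that it is simply connected in Section~\ref{sec: part I}, and negatively curved in Section~\ref{sec: part II}.

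\bigskip
\textbf{Other sources.} The idea of a non-convex core in a product is Guirardel's, for actions on trees~\cite{Gui}. Fioravanti~\cite{Fio} used median subalgebras of products of cube complexes for Nielsen realisation. The proof of our Gluing Lemma follows the proof of Gromov's flag criterion by repeated gluing, as in~\cite{AKP}. The warping argument rests on theorems of Alexander--Bishop and Lytchak--Stadler, which are stated in Section~\ref{sec: prelims}.

\section{Preliminaries}
\label{sec: prelims}

\subsection{Curvature bounds}

Our reference for $\CAT(\kappa)$ spaces and hyperbolic groups is~\cite{BH}. All $\CAT(\kappa)$ spaces are complete, balls are closed, and products carry the $\ell^2$ metric. A space has \emph{curvature at most $\kappa$} if it is locally $\CAT(\kappa)$. A function $u$ is \emph{$\mu$-convex} if $(u\circ\gamma)''\geq\mu$, in the sense of distributions, along every unit speed geodesic $\gamma$. In a $\CAT(0)$ space the squared distance to a point is $2$-convex.

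We write $\pi_A$ for the nearest-point projection to a closed convex subset $A$ of a $\CAT(0)$ space. It is $1$-Lipschitz. For $z\in A$ the angle at $\pi_A(y)$ between $y$ and $z$ is at least $\pi/2$ whenever it is defined, and so
\begin{equation}\label{eq: projection}
d(\pi_A(y),z)^2\leq d(y,z)^2-d(y,A)^2 .
\end{equation}

\begin{lem}\label{lem: directions}
Let $A,A'$ be closed convex subsets of a $\CAT(-1)$ space with a common point, and let $y$ be at distance at least $5$ from each. Let $y^*$ be the point of $[y,\pi_A(y)]$ at distance $t\leq1$ from $y$. Then
\[ d(y^*,A')\leq d(y,A')-\tfrac45 t . \]
\end{lem}
\begin{proof}
Take $z\in A\cap A'$. If $z\neq\pi_A(y)$, the hyperbolic comparison triangle for $y,\pi_A(y),z$ has angle at least $\pi/2$ at $\pi_A(y)$. Its angle at $y$ is therefore at most the angle of parallelism $2\arctan e^{-5}$. So in all cases $y^*$ is within $2e^{-5}\sinh t\leq t/10$ of the point of $[y,z]$ at distance $t$ from $y$. The same holds for the point of $[y,\pi_{A'}(y)]$ at distance $t$ from $y$, and the lemma follows.
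\end{proof}

We use two standard theorems for $\kappa\leq0$. By the Cartan--Hadamard theorem, a complete simply connected length space of curvature at most $\kappa$ is $\CAT(\kappa)$ \cite[II.4.1]{BH}. By Reshetnyak's theorem, two $\CAT(\kappa)$ spaces glued along isometric closed convex subsets form a $\CAT(\kappa)$ space \cite[II.11.1]{BH}. We also need the following three results.

\begin{thm}[Alexander--Bishop~\cite{AB1}]\label{thm: warped}
Let $Z$ and $Z'$ be $\CAT(0)$ spaces, and let $f\colon Z\to(0,\infty)$ be Lipschitz and convex. Then the warped product $Z\times_fZ'$, with length element $\sqrt{|dz|^2+f(z)^2|dz'|^2}$, is $\CAT(0)$.
\end{thm}

\begin{thm}[Gauss Equation~{\cite[Theorem 1]{AB2}}]\label{thm: gauss}
Let $W$ be a length space of curvature at most $\kappa$. Let $\iota\colon Z\to W$ be a length-preserving map from a complete length space, such that for all sufficiently close $x,y\in Z$ we have
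\[ d_Z(x,y)\leq r+\frac{A^2}{24}r^3,\qquad\text{where } r=d_W(\iota x,\iota y). \]
Then $Z$ has curvature at most $\kappa+A^2$.
\end{thm}

Let $e^f\cdot Z$ denote the length space obtained from $Z$ by multiplying the length element by $e^f$. We state the next theorem locally, and with weaker constants than in the original.

\begin{thm}[Lytchak--Stadler~\cite{LS}]\label{thm: conformal}
Let $Z$ be a compact geodesic $\CAT(\kappa)$ space, and let $f\colon Z\to[-1,1]$ be Lipschitz and $\mu$-convex. Put $\kappa'=\kappa-\mu$ if $\mu\geq0$, and $\kappa'=\kappa-4\mu$ if $\mu<0$. If $\kappa'\leq0$, then $e^f\cdot Z$ has curvature at most $e^{-2}\kappa'$.
\end{thm}

\subsection{Weighted products}

\begin{dfn}
Let $P=\prod_aP_a$ be a finite product of geodesic spaces. A system of \emph{weights} is a family $\varphi=(\varphi_a)$ of continuous functions $P\to\R$. The \emph{$\varphi$-length} of a Lipschitz path $c=(c_a)$ is
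\[ L_\varphi(c)=\int\Big(\sum_ae^{2\varphi_a(c(t))}|c_a'(t)|^2\Big)^{1/2}dt , \]
where $|c_a'|$ is the metric speed. We write $d_\varphi$ for the associated length metric.
\end{dfn}

The weights are nearly constant on small sets, so the integrand is almost everywhere the $d_\varphi$-speed of $c$. In particular weights can be imposed in stages, and they add up.

\begin{lem}\label{lem: weights}
There is a universal constant $C_0$ with the following property. Let the spaces $P_a$ be compact and $\CAT(0)$, let $\theta\leq1/10$, and let each $\varphi_a$ be $\theta$-Lipschitz with $|\varphi_a|\leq\theta$.
\begin{enumerate}[i)]
\item If $\gamma$ is the unweighted geodesic from $x$ to $y$, then
\[ L_\varphi(\gamma)\leq d_\varphi(x,y)+C_0\theta^2d(x,y)^3 . \]
\item If $u\colon P\to\R$ is $\ell$-Lipschitz and $\mu$-convex, and $32\,C_0\ell\theta\leq\mu$, then $u$ is $\mu/2$-convex for $d_\varphi$.
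\end{enumerate}
\end{lem}
\begin{proof}
In this proof $C$ stands for universal constants. Let $c$ be a $d_\varphi$-geodesic from $x$ to $y$. Parametrise $c$ and $\gamma$ on $[0,1]$, each with constant speed for its own metric. Put $r=d(x,y)$, $r_a=d(x_a,y_a)$, $v_a=|c_a'|$, $\lambda_a=e^{2\varphi_a(x)}$, and
\[ \nu^2=\sum_a\lambda_a\Big(\int v_a^2-r_a^2\Big). \]
Since $\int v_a\geq r_a$, we have $\int(v_a-r_a)^2\leq\int v_a^2-r_a^2$. The $\CAT(0)$ and Cauchy--Schwarz inequalities give
\begin{align*}
d(c_a(t),\gamma_a(t))^2&\leq(1-t)\,d(c_a(t),x_a)^2+t\,d(c_a(t),y_a)^2-t(1-t)r_a^2\\
&\leq t(1-t)\Big(\int v_a^2-r_a^2\Big).
\end{align*}
Hence $\int\sum_a(v_a-r_a)^2\leq C\nu^2$, and $d(c(t),\gamma(t))\leq C\nu$ for all $t$.

Let $E$ denote the integral of the squared $d_\varphi$-speed. Then
\[ E(c)=d_\varphi(x,y)^2\leq L_\varphi(\gamma)^2\leq E(\gamma), \]
and
\begin{align*}
E(c)-E(\gamma)=\nu^2&+\int\sum_a\big(e^{2\varphi_a(c)}-\lambda_a\big)(v_a^2-r_a^2)\\
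&+\int\sum_a\big(e^{2\varphi_a(c)}-e^{2\varphi_a(\gamma)}\big)r_a^2 .
\end{align*}
The unweighted speed of $c$ is at most $2r$. So $|e^{2\varphi_a(c)}-\lambda_a|\leq C\theta r$, and $\int\sum_a|v_a^2-r_a^2|\leq C\nu r$ by Cauchy--Schwarz. Thus both integrals above are at most $C\theta r^2\nu$ in absolute value, and
\[ 0\geq E(c)-E(\gamma)\geq\nu^2-C\theta r^2\nu . \]
It follows that $\nu\leq C\theta r^2$ and $E(\gamma)-E(c)\leq C\theta^2r^4$. The second inequality gives i).

The first gives $d(c(\frac12),\gamma(\frac12))\leq C_0\theta r^2$ for a suitable $C_0$. So in the situation of ii),
\[ \frac{u(x)+u(y)}2-u\big(c(\tfrac12)\big)\geq\Big(\frac\mu8-C_0\ell\theta\Big)r^2\geq\frac\mu{16}\,d_\varphi(x,y)^2 . \]
This holds for every $d_\varphi$-geodesic $c$, which proves ii).
\end{proof}

\subsection{Product actions}

\begin{dfn}
A \emph{product action} of a group $G$ consists of a finite non-empty $G$-set $I$, proper $\CAT(-1)$ spaces $X_i$ for $i\in I$, and an action of $G$ on $\bigsqcup X_i$. We require that each $g\in G$ maps $X_i$ isometrically onto $X_{gi}$, and that the stabiliser of $i$ acts geometrically on $X_i$.
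\end{dfn}

Given a product action, we put $n=|I|$ and $Y=\prod X_i$. The group $G$ acts properly and isometrically on $Y$ by $(gx)_{gi}=gx_i$. We fix $o\in Y$, and write $\bar g=go$, with coordinates $\bar g_i$.

By the \v Svarc--Milnor lemma, $G$ is hyperbolic and each map $g\mapsto\bar g_i$ is a quasi-isometry from $G$ to $X_i$. We fix a finite presentation of $G$, with word metric $d_G$. We also fix a constant $K_0$ and maps $q_i\colon X_i\to G$ such that
\[ d\big(y,\overline{q_i(y)}_i\big)\leq K_0\qquad\text{for all }y\in X_i . \]
These are quasi-inverses to the maps above; they need not be equivariant. The \emph{shadows} of a point $x\in Y$ are the elements $x^i=q_i(x_i)$ of $G$. A subset of $Y$ lies at bounded distance from $Go$ if and only if the shadows of each of its points form a set of uniformly bounded diameter.

Let $\delta$ be such that for all $g,h,a,b\in G$
\begin{equation}\label{eq: four point}
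d_G(g,a)+d_G(h,b)\leq\max\{d_G(g,b)+d_G(h,a),\,d_G(g,h)+d_G(a,b)\}+2\delta .
\end{equation}
In particular, if the vertex $v$ lies on a geodesic from $a$ to $b$, then
\begin{equation}\label{eq: midpoint}
d_G(g,v)\leq\max\{d_G(g,a)-d_G(v,a),\,d_G(g,b)-d_G(v,b)\}+2\delta .
\end{equation}

\section{Convex hulls}
\label{sec: hulls}

A set $P$ is \emph{$\lambda$-quasiconvex} if every geodesic with ends in $P$ lies within $\lambda$ of $P$. In a Hadamard manifold of pinched negative curvature, the convex hull of such a set stays at bounded distance from it, by work of Anderson~\cite{And} and Bowditch~\cite{Bow}. Without the lower curvature bound this fails~\cite{Anc}. We need a version for singular spaces, in which a growth condition replaces the lower bound.

\begin{prop}\label{prop: hull}
For all $b,\lambda\geq0$ there is $R$ with the following property. Let $P$ be a non-empty $\lambda$-quasiconvex subset of a $\CAT(-1)$ space, such that every ball of radius $r$ contains at most $e^{b(r+1)}$ points of $P$. Then the closed convex hull of $P$ lies within $R$ of $P$.
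\end{prop}
\begin{proof}
In this proof $C$ stands for constants depending only on $b$ and $\lambda$. Put $s=b+1$ and
\[ \Phi(x)=\Big(\sum_{p\in P}\big(\cosh d(x,p)\big)^{-s}\Big)^{-1/s}. \]
The series converges, and $\log\Phi$ is $1$-Lipschitz. We will show that a sublevel set of $\Phi$ is convex.

In a $\CAT(-1)$ space the Gromov product $(p|p')_x$ differs from $d(x,[p,p'])$ by at most a universal constant. So for $p,p'\in P$ we have
\begin{equation}\label{eq: gromov}
(p|p')_x\geq d(x,P)-C .
\end{equation}
Taking $p'$ to be a point of $P$ closest to $x$, we get $d(x,p)\geq d(x,P)+d(p',p)-C$. Summing over $p$ and using the growth bound gives the first of the inequalities
\begin{equation}\label{eq: Phi}
C^{-1}e^{d(x,P)}\leq\Phi(x)\leq\cosh d(x,P),
\end{equation}
and the second is immediate.

Now let $\gamma$ be a unit speed geodesic with interior point $\gamma(0)=x$, where $d(x,P)\geq1$. Let $\theta_p$ be the angle at $x$ between $p$ and the forward direction of $\gamma$, and put $b_p=-\tanh d(x,p)\cos\theta_p$. The angle between $p$ and the backward direction is at least $\pi-\theta_p$. Hence the law of cosines gives, for $\tau$ of either sign,
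\[ \cosh d(\gamma(\tau),p)\geq\cosh d(x,p)\,\cosh\tau\,(1+b_p\tanh\tau). \]
Put $w_p=\Phi(x)^s(\cosh d(x,p))^{-s}$, so that $\sum w_p=1$. Then
\[ \Phi(\gamma(\tau))\geq\Psi(\tau):=\Phi(x)\cosh\tau\,\Big(\sum_pw_p(1+b_p\tanh\tau)^{-s}\Big)^{-1/s}, \]
with equality at $\tau=0$. Since $|b_p|\leq1$, the function $\Psi$ is smooth, and expanding it to second order gives
\[ \Psi''(0)=\Phi(x)\big(1-(s+1)V\big),\qquad V=\sum_pw_pb_p^2-\Big(\sum_pw_pb_p\Big)^2 . \]

The hyperbolic comparison angle $\vartheta$ at $x$ between $p$ and $p'$ satisfies
\[ \sin^2\frac\vartheta2\leq\frac{\cosh d(p,p')}{2\sinh d(x,p)\sinh d(x,p')}\leq Ce^{-2(p|p')_x}. \]
We have $|\theta_p-\theta_{p'}|\leq\vartheta$, so \eqref{eq: gromov} shows that $|b_p-b_{p'}|\leq Ce^{-d(x,P)}$. Thus there is $R_1\geq1$, depending only on $b$ and $\lambda$, such that $\Psi''(0)>0$ whenever $d(x,P)\geq R_1$. In that case neither $\Psi$ nor $\Phi\circ\gamma$ has a local maximum at $0$.

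By \eqref{eq: Phi}, points with $\Phi>\cosh R_1$ are at distance more than $R_1$ from $P$. So a geodesic with ends in the closed set $\{\Phi\leq\cosh R_1\}$ cannot leave it. This set contains $P$, and by \eqref{eq: Phi} again it lies within a distance of $P$ that depends only on $b$ and $\lambda$.
\end{proof}

\section{Gluing}
\label{sec: gluing}

This section contains the gluing step. It produces subsets that are not convex, but still inherit a curvature bound.

\begin{dfn}
A finite family $(C_v)_{v\in V}$ of closed convex subsets of a $\CAT(0)$ space is a \emph{convex system} if the sets have a common point, and the projections $\pi_v=\pi_{C_v}$ satisfy
\[ \pi_v(C_w)\subseteq C_w\qquad\text{for all }v,w\in V . \]
\end{dfn}

\begin{prop}[Gluing Lemma]\label{prop: gluing}
Let $(C_v)_{v\in V}$ be a convex system in a $\CAT(\kappa)$ space $S$, with $\kappa\leq0$. Let $\mathcal E$ be a set of pairs of elements of $V$, not necessarily distinct. Then
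\[ \Omega=\bigcap_{(v,w)\in\mathcal E}(C_v\cup C_w), \]
with its induced length metric, is $\CAT(\kappa)$.
\end{prop}
\begin{proof}
We induct on $|\mathcal E|$. If $\mathcal E$ is empty then $\Omega=S$. Otherwise pick $(v,w)\in\mathcal E$, and put $\Omega_v=\Omega\cap C_v$ and $\Omega_w=\Omega\cap C_w$, so that $\Omega=\Omega_v\cup\Omega_w$.

For each $u\in V$, the projection of $C_v$ to $C_u\cap C_v$ is the restriction of $\pi_u$. Hence the sets $C_u\cap C_v$ form a convex system in $C_v$. The subset determined by this system and by $\mathcal E\smallsetminus\{(v,w)\}$ is $\Omega_v$. So $\Omega_v$ is $\CAT(\kappa)$ in its length metric, and the same is true of $\Omega_w$.

Each $\pi_u$ preserves every set of the system, and so maps $\Omega$ into $\Omega$. In particular $\pi_w$ retracts $\Omega_v$ onto the non-empty closed set $\Omega_v\cap\Omega_w$, without increasing lengths of paths. Geodesics in $\Omega_v$ are unique, so $\Omega_v\cap\Omega_w$ is convex in $\Omega_v$, and the metric it inherits is its own length metric. The same holds in $\Omega_w$. By Reshetnyak's theorem, gluing $\Omega_v$ to $\Omega_w$ along the intersection gives a $\CAT(\kappa)$ metric $d'$ on the set $\Omega$.

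Clearly $d'$ is at least the length metric of $\Omega$. Conversely, consider a path in $\Omega$. If both ends lie in $\Omega_v$, then applying $\pi_v$ shows that its length is at least the $d'$-distance between them, and similarly for $\Omega_w$. If one end lies in each, then the path meets $\Omega_v\cap\Omega_w$, and we apply the previous sentence to its two parts. So the two metrics agree.
\end{proof}

\begin{rmk}
Take $S=[0,1]^V$ and $C_v=\{x_v=0\}$. Then $\Omega$ is a union of coordinate cubes indexed by the cliques of a graph, and the proposition is a case of Gromov's flag criterion. The decomposition in the proof corresponds to the splitting of a right-angled Artin group as an amalgam determined by two non-adjacent vertices.
\end{rmk}

\section{Warping}
\label{sec: warping}

In this section we fix a product action of $G$, and remove the flat directions from a neighbourhood of $Go$ in $Y$. For $p\in Y$ let $B(p)$ be the product of the balls of radius $n^{-1/2}$ about the points $p_i$. It is compact and convex, and lies in the unit ball about $p$.

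\begin{prop}\label{prop: warping}
Let $\rho>1$. There are continuous weights $h=(h_i)$ on $Y$ with $h_{gi}(gx)=h_i(x)$, and constants $C_1,\eps_0>0$, such that the following hold whenever $d(p,Go)\leq\rho-1$.
\begin{enumerate}[i)]
\item On $B(p)$, each $h_i$ is $C_1$-Lipschitz and satisfies $|h_i|\leq C_1$.
\item For $0<\eps\leq\eps_0$, the space $B(p)$ with the weights $\eps h$ is $\CAT(-\eps/20)$.
\end{enumerate}
\end{prop}
\begin{proof}
For $g\in G$ put $r_{g,i}(x)=d(x_i,\bar g_i)$ and $Q_g(x)=d(x,\bar g)^2$. Choose $N$ so that $Q_g(x)\leq N$ whenever $d(x,Go)\leq\rho$ and $r_{g,i}(x)\leq\rho+1$ for some $i$. This is possible because the maps $g\mapsto\bar g_i$ are quasi-isometries.

Let $w\colon\R\to[0,1]$ be smooth and non-increasing, equal to $1$ on $(-\infty,\rho]$ and to $0$ on $[\rho+1,\infty)$. Put $\chi(t)=-\int_t^\infty2\tau w(\tau)\,d\tau$. On $[0,\infty)$ the function $\chi$ is non-decreasing. It differs from $t^2$ by a constant on $[0,\rho]$, and vanishes on $[\rho+1,\infty)$. For a constant $\Lambda>0$, to be chosen shortly, define
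\[ h_i=\sum_{g\in G}w(r_{g,i})\,(Q_g-N)+\Lambda\sum_{g\in G}\chi(r_{g,i}). \]
The sums are locally finite, and the equivariance is clear.

Fix $p$ as in the statement, put $B=B(p)=\prod B_i$, and choose $g_0$ with $d(p,\bar g_0)\leq\rho-1$. Below, $C$ stands for constants independent of $p$ and $\eps$, and $\eps$ is small in terms of these constants. The number of terms of $h_i$ that do not vanish on $B$ is uniformly bounded, and each term is uniformly bounded and Lipschitz there. This gives i).

On $B$ we have $r_{g_0,i}\leq\rho$. So with $Q=\frac12Q_{g_0}$ we can write $h_i=a_i+k_i+Q$, where
\begin{align*}
a_i&=\Lambda\sum_{g\neq g_0}\chi(r_{g,i}),\\
k_i&=Q+\Lambda r_{g_0,i}^2+\sum_{g\neq g_0}w(r_{g,i})(Q_g-N)+\text{constant}.
\end{align*}
Once $\Lambda$ is fixed, all three functions are bounded by $C$ and $C$-Lipschitz on $B$. Note that $a_i$ depends only on $x_i$.

\begin{claim}
If $\Lambda$ is large, independently of $p$, then $k_i$ is $\frac12$-convex on $B$, and $a_i$ is $(-C)$-convex on $B_i$.
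\end{claim}
\begin{proof}
Take a unit speed geodesic in $B$, whose $i$th coordinate has speed $s\leq1$. Along it, $r=r_{g,i}$ is convex and $s$-Lipschitz, and $Q_g$ is convex. As measures,
\begin{align*}
\big(w(r)(Q_g-N)\big)''={}&w(r)Q_g''+w'(r)(Q_g-N)r''\\
&+w''(r)(Q_g-N)(r')^2+2w'(r)r'Q_g' .
\end{align*}
The first term is non-negative. So is the second, since $w'\leq0$, and $Q_g\leq N$ wherever $w'(r)\neq0$. The last two terms are bounded by a constant times $s$. Summing over $g$ gives
\[ k_i''\geq1+2\Lambda s^2-C_2s, \]
with $C_2$ independent of $\Lambda$ and $p$. The right-hand side is at least $\frac12$ if $4\Lambda\geq C_2^2$. Finally, $\chi(r)''=\chi'(r)r''+\chi''(r)(r')^2\geq-\sup|\chi''|$, which gives the statement about $a_i$.
\end{proof}

We fix such a $\Lambda$, and impose the three summands of $\eps h_i$ one at a time.

\smallskip\noindent\textbf{Step 1: the weights $\eps a_i$.}
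The ball $B_i$ is $\CAT(-1)$, and $\eps a_i$ is $(-C\eps)$-convex. By Theorem~\ref{thm: conformal}, the space $Z_i=e^{\eps a_i}\cdot B_i$ has curvature at most $0$. It is compact and contractible, and hence $\CAT(0)$. The product $Z=\prod Z_i$ is $B$ with the weights $\eps a$. By Lemma~\ref{lem: weights} ii), each $k_i$ is $\frac14$-convex on $Z$.

\smallskip\noindent\textbf{Step 2: the weights $\eps k_i$.}
Let $Z'$ be $Z$ with the weights $\eps k$. We show that $Z'$ has curvature at most $C\eps^2$.

Put $f_i=(e^{2\eps k_i}-\frac12)^{1/2}$. This is a smooth function of $\eps k_i$, with derivative at least $1$. So $f_i''\geq\eps/4-C\eps^2\geq0$ along unit speed geodesics of $Z$. Let $\hat Z$ be $Z$ with its metric divided by $\sqrt{2n}$. By Theorem~\ref{thm: warped}, the space
\[ W=\prod_{i\in I}\big(\hat Z\times_{f_i}Z_i\big) \]
is $\CAT(0)$. Under the diagonal map $\iota(z)=(z,z_i)_{i\in I}$, the squared length element of $W$ pulls back to
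\[ \frac n{2n}\sum_i|dz_i|^2+\sum_if_i^2|dz_i|^2=\sum_ie^{2\eps k_i}|dz_i|^2 . \]
So $\iota\colon Z'\to W$ preserves lengths.

The space $W$ is itself a weighted product of the compact $\CAT(0)$ spaces $\hat Z$ and $Z_i/\sqrt2$, with weights $0$ and $\log(\sqrt2f_i)$ respectively. These weights are bounded by $C\eps$ and are $C\eps$-Lipschitz. The unweighted geodesic between two points of $\iota(Z)$ stays in $\iota(Z)$, since it is the image of a geodesic of $Z$. Lemma~\ref{lem: weights} i) therefore gives
\[ d_{Z'}(x,y)\leq d_W(\iota x,\iota y)+C\eps^2d_W(\iota x,\iota y)^3 , \]
and Theorem~\ref{thm: gauss} gives the required bound.

\smallskip\noindent\textbf{Step 3: the factor $e^{\eps Q}$.}
The function $Q$ is $1$-convex on $B$. By Lemma~\ref{lem: weights} ii), applied to the weights $\eps(a+k)$, it is $\frac12$-convex on $Z'$. Apply Theorem~\ref{thm: conformal} to $\eps Q$ on a small convex $\CAT(C\eps^2)$ ball about an arbitrary point of $Z'$. We find that $e^{\eps Q}\cdot Z'$ has curvature at most
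\[ e^{-2}(C\eps^2-\eps/2)\leq-\eps/20 . \]
This space is $B$ with the weights $\eps h$. It is compact and contractible, so the Cartan--Hadamard theorem gives ii).
\end{proof}

\section{Proof of the main theorem: preliminaries}
\label{sec: main}

We will prove the following more precise statement.

\begin{thm}\label{thm: core}
For every product action of $G$ there are a non-empty closed $G$-invariant subset $\Omega\subseteq Y$ and a $G$-invariant metric on $\Omega$, inducing the subspace topology, such that $\Omega$ is a proper $\CAT(-1)$ space on which $G$ acts geometrically.
\end{thm}

This implies the theorem of the introduction. Indeed, suppose that $H<G$ has finite index and acts geometrically on a proper $\CAT(-1)$ space $X$. Then $G\times_HX$ is a disjoint union of copies of $X$ indexed by $I=G/H$, and the natural action of $G$ on it is a product action.

Two consequences can be drawn at once.

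\begin{cor}\label{cor: commensurable}
If two groups have isomorphic subgroups of finite index and one of them is $\CAT(-1)$, then so is the other.
\end{cor}
\begin{proof}
A geometric action restricts to a geometric action of any subgroup of finite index. Now apply the main theorem.
\end{proof}

\begin{cor}\label{cor: nielsen}
Let $\Gamma$ be the fundamental group of a compact connected locally $\CAT(-1)$ length space, and let $F<\Out(\Gamma)$ be finite. Then there is a compact locally $\CAT(-1)$ space with fundamental group $\Gamma$, on which $F$ acts by isometries inducing the given outer action.
\end{cor}
\begin{proof}
The group $\Gamma$ is torsion-free and hyperbolic. If it is cyclic, we use a point or a circle. Otherwise it has trivial centre, and so has finite index in the preimage $G$ of $F$ in $\Aut(\Gamma)$. Let $G$ act geometrically on a proper $\CAT(-1)$ space $\Omega$. Then $\Gamma$ acts freely, and the action of $F=G/\Gamma$ on $\Omega/\Gamma$ is as required.
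\end{proof}

From now on we fix a product action. We write $O(1)$ for a quantity bounded in terms of the data fixed in Section~\ref{sec: prelims}. The construction depends on an integer $D$, which is taken to be large compared with the finitely many such bounds that occur below.

\subsection{Constructing the half-spaces}

By a \emph{segment} we mean an oriented geodesic edge path $\sigma$ of length $2D$ in the Cayley graph of $G$. We write $\sigma^-$ for its reverse and $m_\sigma$ for its middle vertex. If $\sigma$ runs from $a$ to $b$, put
\[ t_\sigma(g)=\tfrac12\big(d_G(g,a)-d_G(g,b)\big)\in[-D,D]. \]
This function is $1$-Lipschitz, vanishes at $m_\sigma$, and satisfies $t_{\sigma^-}=-t_\sigma$. For a constant $K$ let
\[ P_\sigma=\{g\in G\mid t_\sigma(g)\leq D-K\}. \]
A \emph{side} is a pair $\alpha=(\sigma,i)$, with $\sigma$ a segment and $i\in I$. We define $A_\alpha\subseteq X_i$ to be the closed $K_0$-neighbourhood of the closed convex hull of $\{\bar g_i\mid g\in P_\sigma\}$. It is closed and convex.

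\begin{lem}\label{lem: half-spaces}
There is $K=O(1)$ such that, for every side $\alpha=(\sigma,i)$ and every $y\in X_i$,
\begin{enumerate}[i)]
\item if $t_\sigma(q_i(y))\leq D-K$, then $y\in A_\alpha$;
\item if $d(y,A_\alpha)\leq10$, then $t_\sigma(q_i(y))<D$.
\end{enumerate}
\end{lem}
\begin{proof}
Part i) holds by definition, for any $K$.

The function $t_\sigma$ is non-decreasing along geodesics issuing from $a$. So $P_\sigma$ contains the vertices of every geodesic from $a$ to a point of $P_\sigma$. By the stability of quasi-geodesics and the thinness of triangles, the image of $P_\sigma$ in $X_i$ is $\lambda$-quasiconvex, with $\lambda$ independent of $\sigma$, $D$ and $K$. It satisfies the growth condition of Proposition~\ref{prop: hull} uniformly, because $g\mapsto\bar g_i$ is a quasi-isometry. Hence there is $K'$, independent of $\sigma$, $D$ and $K$, such that $d(y,A_\alpha)\leq10$ implies $d_G(q_i(y),P_\sigma)\leq K'$. Take $K=K'+1$.
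\end{proof}

\subsection{Constructing the core}

Choose $M\geq100$ such that $d(x,\bar g)+1\leq\sqrt M$ whenever all shadows of $x$ lie within $4D$ of $g$. Put
\[ \eta=\tfrac12M^{-3/2}\qquad\text{and}\qquad\zeta=2\eta\sqrt M=1/M . \]
For a side $\alpha=(\sigma,i)$ we define two functions on $Y$ by
\begin{align*}
U_\alpha(x)&=d(x_i,A_\alpha)+\eta\,d(x,\bar m_\sigma)^2,\\
u_\alpha(x)&=d(x_i,A_\alpha)+\eta\min\{d(x,\bar m_\sigma)^2,M\}.
\end{align*}
The function $U_\alpha$ is $2\eta$-convex, and $u_\alpha\leq U_\alpha$. The second summand of $u_\alpha$ is $\zeta$-Lipschitz and takes values in $[0,1]$. In particular $u_\alpha$ is $2$-Lipschitz.

\begin{dfn}
A \emph{clause} is a pair of sides of the form $\alpha=(\sigma,i)$, $\beta=(\sigma^-,k)$. A point $x\in Y$ \emph{satisfies} the clause if
\[ u_\alpha(x)\leq10\qquad\text{or}\qquad u_\beta(x)\leq10 . \]
The clause is \emph{tight} at $x$ if $x_i\notin A_\alpha$ and $x_k\notin A_\beta$. The \emph{core} $\Omega$ is the set of points of $Y$ that satisfy every clause.
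\end{dfn}

The core is closed. It is $G$-invariant, since $G$ permutes the clauses and $u_{g\alpha}(gx)=u_\alpha(x)$. If a clause is not tight at $x$, then one of its two functions is at most $1$ at $x$, and so the clause is satisfied on the whole unit ball about $x$. If it is tight at $x$, then Lemma~\ref{lem: half-spaces} i) gives
\begin{equation}\label{eq: tight}
t_\sigma(x^i)>D-K\qquad\text{and}\qquad t_\sigma(x^k)<-(D-K).
\end{equation}

\begin{claim}\label{claim: cocompact}
Any two shadows of a point of $\Omega$ are at distance less than $2D$. Hence $\Omega$ lies at bounded distance from $Go$.
\end{claim}
\begin{proof}
Suppose that $d_G(x^i,x^k)\geq2D$, and let $\sigma$ be a segment contained in a geodesic from $x^k$ to $x^i$, with the same orientation. Then $t_\sigma(x^i)=t_{\sigma^-}(x^k)=D$. By Lemma~\ref{lem: half-spaces} ii), the point $x$ does not satisfy the clause $(\sigma,i)$, $(\sigma^-,k)$.
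\end{proof}

The next claim says that all clauses which matter at a given point have nearly the same centre.

\begin{claim}\label{claim: centres}
Let $x\in\Omega$. Only finitely many clauses are tight at $x$. If $\alpha=(\sigma,i)$ and $\beta=(\tau,j)$ are sides of such clauses (possibly of different ones), then
\begin{enumerate}[i)]
\item all shadows of $x$ lie within $D+O(1)$ of $m_\sigma$, and so $d(\cdot,\bar m_\sigma)\leq\sqrt M$ and $u_\alpha=U_\alpha$ on the unit ball about $x$;
\item the $i$th coordinate of $\bar m_\tau$ lies in $A_\alpha$.
\end{enumerate}
\end{claim}
\begin{proof}
Suppose that the clause $(\sigma,i)$, $(\sigma^-,k)$ is tight at $x$, and that $\sigma$ runs from $a$ to $b$. Put
\[ S_1=d_G(x^i,a)+d_G(x^k,b),\qquad S_2=d_G(x^i,b)+d_G(x^k,a). \]
By \eqref{eq: tight} we have $S_1-S_2>4(D-K)>2\delta$. So \eqref{eq: four point} and Claim~\ref{claim: cocompact} give
\[ S_1\leq d_G(x^i,x^k)+2D+2\delta<4D+2\delta , \]
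and therefore $S_2<4K+2\delta$. Thus each end of $\sigma$ lies within $O(1)$ of a shadow of $x$. This leaves finitely many possibilities for the clause.

Every shadow of $x$ is now within $2D+O(1)$ of both $a$ and $b$, and \eqref{eq: midpoint} gives i). The ends of $\tau$ also lie within $O(1)$ of shadows of $x$, and hence within $D+O(1)$ of $m_\sigma$. Applying \eqref{eq: midpoint} to $\tau$ gives $d_G(m_\sigma,m_\tau)=O(1)$. So $m_\tau\in P_\sigma$, which proves ii).
\end{proof}

\section{Proof of the main theorem: part I}
\label{sec: part I}

In this section we show that $\Omega$, with the subspace topology, is path-connected and simply connected.

Map the Cayley graph of $G$ to $Y$ by sending $g$ to $\bar g$ and edges to geodesics. Choose $\rho_0=O(1)$ such that the image of each edge or relator loop starting at $g$ lies in the ball of radius $\rho_0$ about $\bar g$. Balls in $Y$ are contractible. So the image of every closed edge path is null-homotopic in the $\rho_0$-neighbourhood of $Go$. The shadows of a point of this neighbourhood have diameter $O(1)$, so by \eqref{eq: tight} no clause is tight there. Thus the neighbourhood is contained in $\Omega$.

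\begin{claim}\label{claim: segments}
Let $x\in\Omega$, and suppose that all shadows of $x$ lie within $3D/2$ of $g\in G$. If $d(z,\bar g)\leq\rho_0$, then the geodesic $[x,z]$ of $Y$ lies in $\Omega$.
\end{claim}
\begin{proof}
Consider a clause $\alpha=(\sigma,i)$, $\beta=(\sigma^-,k)$. The shadows of $z$ lie within $O(1)$ of $g$.

Suppose first that $z_i\notin A_\alpha$. Then $t_\sigma(g)\geq D-O(1)$ by Lemma~\ref{lem: half-spaces} i). So both $t_\sigma(x^k)$ and $t_\sigma(z^k)$ are at least $-D/2-O(1)\geq-(D-K)$. Hence $x_k$ and $z_k$ lie in the convex set $A_\beta$, and $u_\beta\leq1$ on $[x,z]$. The case $z_k\notin A_\beta$ is symmetric.

Now suppose that $z_i\in A_\alpha$ and $z_k\in A_\beta$. If the clause is not tight at $x$, then $x_i\in A_\alpha$ or $x_k\in A_\beta$, and we conclude by convexity as before. If it is tight, then by Claim~\ref{claim: centres} i) the shadows of both $x$ and $z$ lie within $4D$ of $m_\sigma$. We may assume that $u_\alpha(x)\leq10$. Then $U_\alpha(x)=u_\alpha(x)\leq10$ and $U_\alpha(z)=u_\alpha(z)\leq1$. Since $U_\alpha$ is convex, $u_\alpha\leq U_\alpha\leq10$ on $[x,z]$.
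\end{proof}

\begin{claim}\label{claim: simply connected}
The core is path-connected and simply connected.
\end{claim}
\begin{proof}
Given $x\in\Omega$, take two of its shadows at maximal distance. Let $g(x)$ be a vertex as close as possible to the middle of a geodesic between them. By Claim~\ref{claim: cocompact} and \eqref{eq: midpoint}, all shadows of $x$ lie within $D+O(1)$ of $g(x)$. By Claim~\ref{claim: segments}, the point $x$ is joined in $\Omega$ to the image of the Cayley graph. So $\Omega$ is path-connected.

Now take a loop in $\Omega$, and divide it into arcs of diameter at most $1$. Let $c$ be one of the arcs, running from $x$ to $x'$, and choose a geodesic edge path from $g(x)$ to $g(x')$. Every shadow of every point of $c$ lies within $D+O(1)$ of both $g(x)$ and $g(x')$. By \eqref{eq: midpoint}, it lies within $3D/2$ of every vertex of the edge path.

Let $\omega$ be the image of the edge path in $Y$. By Claim~\ref{claim: segments}, every geodesic from a point of $c$ to a point of $\omega$ lies in $\Omega$. Geodesics depend continuously on their ends, so $c$ is homotopic in $\Omega$, relative to its ends, to the concatenation of $[x,\overline{g(x)}]$, $\omega$ and $[\overline{g(x')},x']$. Doing this for every arc, we see that the loop is freely homotopic to the image of a closed edge path. This image is null-homotopic in $\Omega$.
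\end{proof}

\section{Proof of the main theorem: part II}
\label{sec: part II}

It remains to give $\Omega$ a metric of negative curvature. By Claim~\ref{claim: cocompact} there is $\rho>1$ such that $\Omega$ lies within $\rho-1$ of $Go$. Let $h$, $C_1$ and $\eps_0$ be given by Proposition~\ref{prop: warping}. We fix a positive $\eps\leq\eps_0$ which is small in terms of $\eta$ and $C_1$; it will not depend on the point $p$ below. Let $d_\Omega$ be the $G$-invariant length metric on $\Omega$ defined by the $\eps h$-lengths of paths in $\Omega$.

\subsection{The local model}

Fix $p\in\Omega$. Let $d_\eps$ be the metric on $B=B(p)$ given by the weights $\eps h$, and keep the notation $d$ for the metric of $Y$. The space $(B,d_\eps)$ is $\CAT(-\eps/20)$, and
\begin{equation}\label{eq: bilipschitz}
e^{-C_1\eps}d\leq d_\eps\leq e^{C_1\eps}d\qquad\text{on }B .
\end{equation}

Let $V$ be the finite set of sides $\alpha$ that belong to a clause tight at $p$ and satisfy $u_\alpha(p)=10$. For $\alpha\in V$ put
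\[ C_\alpha=\{x\in Y\mid U_\alpha(x)\leq10\}. \]
This is a closed convex subset of $Y$ containing $p$. By Claim~\ref{claim: centres} i), on the unit ball about $p$ the function $U_\alpha$ equals $u_\alpha$, and so is $2$-Lipschitz. It is also $2\eta$-convex. Since $\eps$ is small in terms of $\eta$, Lemma~\ref{lem: weights} ii) shows that $C_\alpha\cap B$ is convex for $d_\eps$.

Let $S$ be a small $d_\eps$-ball about $p$. We take it to lie within $d$-distance $1/(10\sqrt n)$ of $p$. We also take it so small that, for each side $\alpha\notin V$ of a clause tight at $p$, the function $u_\alpha-10$ has constant sign on $S$. Then the condition that a clause imposes on a point $x\in S$ is either vacuous, or reads $x\in C_\alpha\cup C_\beta$ for some $\alpha,\beta\in V$, possibly equal. So
\begin{equation}\label{eq: local}
\Omega\cap S=S\cap\bigcap_{(\alpha,\beta)\in\mathcal E}(C_\alpha\cup C_\beta)
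\end{equation}
for some set $\mathcal E$ of pairs of elements of $V$.

\subsection{Verifying the projection condition}

We begin with the unweighted metric, where the condition holds with a definite margin.

\begin{claim}\label{claim: margin}
Let $\alpha,\beta\in V$ and $y\in S\smallsetminus C_\alpha$. Let $y'$ be the projection of $y$ to $C_\alpha$ in $(Y,d)$, and put $s=d(y,y')$. Then
\[ U_\beta(y')\leq U_\beta(y)-\eta s . \]
\end{claim}
\begin{proof}
Write $\alpha=(\sigma,i)$, $\beta=(\tau,j)$, $m=\bar m_\sigma$ and $m'=\bar m_\tau$. By Claim~\ref{claim: centres} ii) we have $m'_i\in A_\alpha$ and $m_j\in A_\beta$; also $m'_j\in A_\beta$. Since $u_\alpha(p)=u_\beta(p)=10$ and $d(y,p)\leq1/10$, we have
\[ d(y_i,A_\alpha)\geq8,\qquad d(y_j,A_\beta)\geq8,\qquad s\leq1/10 . \]
The points $y$, $y'$, and those obtained from $y$ below, all lie in the unit ball about $p$. On this ball $d(\cdot,m)^2$ and $d(\cdot,m')^2$ are $2\sqrt M$-Lipschitz.

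\smallskip\noindent\textbf{Step 1: locating $y'$.}
Put $\Delta=U_\alpha(y)-10$, so that $0<\Delta\leq1/5$. Moving $y_i$ a distance $\Delta/(1-\zeta)$ towards $\pi_{A_\alpha}(y_i)$ brings $y$ into $C_\alpha$. Hence $\Delta\geq(1-\zeta)s$. Since $U_\alpha(y')\leq10$, we get
\[ d(y'_i,A_\alpha)\leq d(y_i,A_\alpha)-\Delta+\zeta s\leq d(y_i,A_\alpha)-s^*,\qquad s^*=(1-2\zeta)s . \]
Let $y^*$ be obtained from $y$ by moving $y_i$ a distance $s^*$ towards $\pi_{A_\alpha}(y_i)$. This is the projection of $y$ to the convex set
\[ \{z\in Y\mid d(z_i,A_\alpha)\leq d(y_i,A_\alpha)-s^*\}, \]
which contains $y'$. By \eqref{eq: projection},
\begin{equation}\label{eq: close}
d(y^*,y')\leq\sqrt{s^2-(s^*)^2}\leq2\sqrt\zeta\,s .
\end{equation}

\smallskip\noindent\textbf{Step 2: the distance to $m'$.}
Apply Lemma~\ref{lem: directions} to $A_\alpha$ and $\{m'_i\}$. It gives $d(y^*_i,m'_i)\leq d(y_i,m'_i)-\frac45s^*$. Both distances are at least $7$, and $s^*\geq0.98\,s$, so
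\[ d(y^*,m')^2\leq d(y,m')^2-10s . \]
By \eqref{eq: close}, replacing $y^*$ by $y'$ changes the left-hand side by at most $4\sqrt{M\zeta}\,s=4s$. Hence $d(y',m')^2\leq d(y,m')^2-s$.

\smallskip\noindent\textbf{Step 3: the distance to $A_\beta$.}
It now suffices to show that $d(y'_j,A_\beta)\leq d(y_j,A_\beta)$.

If $j=i$, then $m'_i\in A_\alpha\cap A_\beta$. Lemma~\ref{lem: directions} and \eqref{eq: close} give
\[ d(y'_i,A_\beta)\leq d(y_i,A_\beta)-\tfrac45s^*+2\sqrt\zeta\,s\leq d(y_i,A_\beta), \]
because $\zeta\leq1/100$.

If $j\neq i$, replace the coordinate $y'_j$ by its projection to the geodesic $[y_j,m_j]$. This increases neither its distance to $y_j$ nor its distance to $m_j$. The resulting point therefore lies in $C_\alpha$ and is no further from $y$ than $y'$ is, so it equals $y'$. Thus $y'_j\in[y_j,m_j]$. Since $m_j\in A_\beta$, the inequality follows from the convexity of $d(\cdot,A_\beta)$.
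\end{proof}

\begin{claim}\label{claim: system}
The sets $C_\alpha\cap S$, for $\alpha\in V$, form a convex system in $(S,d_\eps)$.
\end{claim}
\begin{proof}
The sets are closed and convex, and they contain $p$. Let $\alpha,\beta\in V$ and $y\in C_\beta\cap S$, and let $\hat y$ be the projection of $y$ to $C_\alpha\cap B$ in $(B,d_\eps)$. This projection is $1$-Lipschitz and fixes $p$. So $\hat y$ lies in $S$, and is the projection of $y$ to $C_\alpha\cap S$. We must show that $\hat y\in C_\beta$, and we may assume that $y\notin C_\alpha$.

Let $y'$ and $s$ be as in Claim~\ref{claim: margin}. We have $d(y',p)\leq d(y,p)$, so $y'\in B$, and hence $d_\eps(y,\hat y)\leq d_\eps(y,y')$. By \eqref{eq: bilipschitz}, $d(y,\hat y)\leq e^{2C_1\eps}s$. As $\hat y\in C_\alpha$, the inequality \eqref{eq: projection} in $(Y,d)$ gives
\[ d(y',\hat y)\leq\sqrt{e^{4C_1\eps}-1}\;s\leq\eta s/2 , \]
where the last step uses that $\eps$ is small in terms of $\eta$ and $C_1$. Since $U_\beta$ is $2$-Lipschitz on $B$, Claim~\ref{claim: margin} yields $U_\beta(\hat y)\leq U_\beta(y)\leq10$.
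\end{proof}

\subsection{Conclusion}

By \eqref{eq: local}, Claim~\ref{claim: system} and the Gluing Lemma, the set $\Omega\cap S$ is $\CAT(-\eps/20)$ in the length metric induced by $d_\eps$.

By \eqref{eq: local} again, $\Omega\cap S$ is a union of $d_\eps$-convex sets containing $p$. So $d_\Omega(p,y)\leq d_\eps(p,y)$ for all $y\in\Omega\cap S$. On the other hand, $d_\Omega\geq e^{-C_1\eps}d$ everywhere on $\Omega$. Since $p$ was arbitrary and $\Omega$ is connected, $d_\Omega$ is finite and induces the subspace topology. Its closed balls are closed bounded subsets of $Y$, and hence compact. So $(\Omega,d_\Omega)$ is a proper length space.

A path that starts near $p$ and leaves $S$ has length bounded away from zero. Hence on a small ball about $p$ the metric $d_\Omega$ agrees with the length metric of $\Omega\cap S$. Thus $(\Omega,d_\Omega)$ has curvature at most $-\eps/20$. It is simply connected by Claim~\ref{claim: simply connected}, and so it is $\CAT(-\eps/20)$ by the Cartan--Hadamard theorem.

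The group $G$ acts on $(\Omega,d_\Omega)$ by isometries. The action is proper because the action on $Y$ is, and it is cocompact by Claim~\ref{claim: cocompact}. Multiplying $d_\Omega$ by $\sqrt{\eps/20}$ makes $\Omega$ a $\CAT(-1)$ space. This completes the proof of Theorem~\ref{thm: core}. \qed

\end{document}
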